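# Maximal ionization of atoms in strong magnetic fields: the sharp constant 2 up to doubly exponential field strengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nucleus of charge $Z\ge1$ in a homogeneous magnetic field $B$ binds at most $C(Z+\log\log(B+e^e))$ electrons. If $Z\to\infty$, $B/Z^3\to\infty$ and $\log\log B=o(Z)$, the maximal number is $2Z+o(Z)$. This proves a conjecture of Lieb, Solovej and Yngvason in that range, where the best previous bound was of order $Z\log^2(B/Z^3)$. These results concern the full three-dimensional Pauli Hamiltonian. We prove the same upper bounds for the one-dimensional models of Brummelhuis and Ruskai.

## 1. Results

Let $\mathbf A=\frac12(0,0,B)\times x$ and $T=[\sigma\cdot(-i\nabla+\mathbf A)]^2$, and consider

$$H_N=\sum_{j=1}^N\Big(T_j-\frac Z{|x_j|}\Big)+\sum_{j<k}\frac1{|x_j-x_k|}\qquad\text{on }\bigwedge^N L^2(\mathbb R^3;\mathbb C^2).$$

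The energy $E_N=\inf\operatorname{spec}H_N$ is nonincreasing in $N$. Let $N_{\max}$ be the largest $N$ with $E_N<E_{N-1}$, and let $N_c$ be the largest $N$ for which $E_N$ is an eigenvalue. By the HVZ theorem, $N_{\max}\le N_c$ (see [Se]).

### Previous results

For $B=0$, Lieb [Li] proved $N_c<2Z+1$, and a recent preprint [OA] claims $N_{\max}\le Z+C$. Strong fields behave differently.

* Lieb, Solovej and Yngvason [LSY] proved $\liminf N_{\max}/Z\ge2$ as $Z\to\infty$ and $B/Z^3\to\infty$. They conjectured that $2$ is also an upper bound (see [BR2, §1]).
* For one-dimensional models, Brummelhuis and Ruskai obtained $2Z+1+c\sqrt B$ in [BR1]. The main theorem of [BR2] gives $2Z+A_\alpha Z^{1+\alpha}$ for $a_2Z^{\gamma}\le B<a_1\exp(Z^{\alpha/4})$, where $\gamma>2$ or $\gamma>3$ depending on the model. That paper also gives $3Z+1+AZ\log Z\,|\log(Z^2/B)|$.
* For the full Hamiltonian, Seiringer [Se, Theorem 2] proved for all $Z>0$ and $B\ge0$ that
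$$N_c<2Z+1+CZ^{1/3}+CZ\min\{(B/Z^3)^{2/5},\,1+\log^2(B/Z^3)\}.\tag{1}$$
* Hainzl and Seiringer [HS] proved an analogue of (1) for a density matrix functional. Nam [Na] lowered the coefficient $2$ to $1.22$ for $B\ll Z^3$. For $B\gg Z^3$ his bound is also of order $Z\log^2(B/Z^3)$.

To my knowledge, no bound $N_c=O(Z)$ was known along any sequence with $B/Z^3\to\infty$. The question of a linear bound is raised in [Se] and [BD].

### New results

**Theorem 1.** Let $Z\ge1$.

(a) There is a universal constant $C$ such that, for all $B\ge0$,
$$N_c\le C\big(Z+\log\log(B+e^e)\big).$$

(b) For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $B\ge C_\varepsilon Z^3$,
$$N_c\le(2+\varepsilon)Z+C_\varepsilon\log\log(B/Z^3).$$

Combining (b) with the lower bound of [LSY] gives the following.

**Corollary 2.** If $Z\to\infty$, $B/Z^3\to\infty$ and $\log\log B=o(Z)$, then $N_{\max}/Z\to2$ and $N_c/Z\to2$.

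For the one-dimensional models, consider on $L^2(\mathbb R^N)$ the operator, defined by its quadratic form,
$$h=\sum_j\big(-\partial_{z_j}^2-ZV_j(z_j)\big)+\sum_{j<k}W_{jk}(z_j-z_k).$$
Assume that, for some $d>0$,
$$V_j(z)\le\min\{1/|z|,\,4/d\},\qquad W_{jk}(z)\ge 1/(|z|+d).\tag{2}$$
As in [BR2, §3.3], we compare $h$ with the operators $h^{(k)}$ obtained by deleting all terms involving $z_k$. We say that $h$ *has a bound state* if it has an eigenvalue $E\le\min_k\inf\operatorname{spec}h^{(k)}$.

**Theorem 3.** Suppose that $Z\ge1$, that (2) holds, and that $h$ has a bound state.

(a) $N\le C\big(Z+\log\log(d^{-1}+e^e)\big)$, with $C$ universal.

(b) For every $\varepsilon>0$ there is $C_\varepsilon$ such that $Zd\le1/C_\varepsilon$ implies
$$N\le(2+\varepsilon)Z+C_\varepsilon\log\log\frac1{Zd}.$$

The main theorem of [BR2] assumes $\widetilde V_j\le\mathsf V_\mu$ and $\widetilde W_{jk}(x)\ge2^{-1/2}\mathsf V_{\nu-1}(x/\sqrt2)$ with $0\le\nu\le2\mu$. Here $\mathsf V_\mu$ is the Coulomb potential averaged over the $\mu$-th Landau orbital.

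**Corollary 4.** Assume these hypotheses, or consider the Slater model of [BR2], for which $\nu=2N-2$. For all $Z\ge1$ and $B>0$, a bound state requires $N\le C(Z+\log\log(B+e^e))$. As $Z\to\infty$ with $\log\log B=o(Z)$, it requires
$$N\le(2+o(1))Z,$$
provided that either $\nu=O(1)$ and $B/Z^2\to\infty$, or $\nu=O(N)$ and $B/Z^3\to\infty$.

Thus the error $A_\alpha Z^{1+\alpha}$ in [BR2] becomes $o(Z)$, on a larger range of fields. For the Slater model, $4Z+A_\alpha Z^{1+\alpha}$ becomes $2Z+o(Z)$.

**What is not proved.** I do not remove the additive term $\log\log B$. A bound uniform as $B\to\infty$ at fixed $Z$ remains open, as does Corollary 2 without the condition $\log\log B=o(Z)$.

### Method and credit

We divide space into a core, a thin tube along the field, and an exterior. An energy estimate shows that the core holds about $2Z$ electrons. The core then overscreens the nucleus, which nearly empties the exterior. In the tube, short-range repulsion leaves room for only $\varepsilon Z$ electrons, plus a bounded number per dyadic scale. There are about $\log\log B$ such scales. The transverse localization errors, which would normally be prohibitive, are negligible because the transverse Pauli energy of a ground state is very small.

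Testing the eigenvalue equation with a one-particle weight is the Benguria–Lieb method [Li], used for Pauli operators in [Se] and with quadratic weights in [Na]. The limiting density $\rho$ below and the approximation by delta potentials come from [LSY, BSY]. Softening an interaction with kinetic energy goes back to Dyson [Dy]. Lemma 10 is a local exclusion estimate in the spirit of [LPS].

Apart from textbook facts, the proof of Theorem 1 uses two published results. One is (1). The other is the bound [HLT]
$$\sum_i|e_i|^{1/2}\le\tfrac12\int V\tag{3}$$
for the negative eigenvalues $e_i$ of $-\partial_z^2-V$ on $L^2(\mathbb R)$, where $V\ge0$.

Throughout, $C$ denotes universal constants, and subscripts indicate other dependence. Operator inequalities are inequalities of quadratic forms.

## 2. One-dimensional inequalities

Write $p=-i\partial_z$, and let $\delta$ denote the form $|u(0)|^2$. For an interval $I$, let $3I$ be the concentric interval of triple length. Functions may be vector valued.

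**Lemma 5.**

(a) If $w\ge0$, $\alpha>0$ and $0\le m\le\int_Iw$, then
$$\alpha\int_I|u'|^2+\int_Iw|u|^2\ge\frac m{1+m|I|/\alpha}\,\sup_I|u|^2 .$$

(b) Let $I$ run over finitely many intervals of a grid of mesh $b$. If $w_I\ge0$, $t_I\in[0,1]$ and $\int_{3I}w_I\ge bt_I$, then
$$3b\,p^2+\sum_Iw_I\ge(1+3b)^{-1}\sum_It_I1_I .$$

(c) For $0<s\le1$,
$$\frac1{\max\{|z|,s\}}\le2\log(1/s)\,\delta+C(p^2+1).$$

*Proof.* (a) We may assume $\int_Iw=m>0$. For $z,z'\in I$ we have $|u(z)|\le|u(z')|+|I|^{1/2}\|u'\|_{L^2(I)}$. Average over $z'$ with weight $w/m$ and apply Cauchy–Schwarz. This gives
$$|u(z)|^2\le\Big(\frac1m+\frac{|I|}\alpha\Big)\Big(\int_Iw|u|^2+\alpha\int_I|u'|^2\Big).$$

(b) Apply (a) on each $3I$ with $\alpha=b$ and $m=bt_I$, and sum.

(c) The left side is at most $1$ outside $[-1,1]$, and its integral over $[-1,1]$ is $2+2\log(1/s)$. Now use $|u(z)|^2\le|u(0)|^2+C|z|^{1/2}\|u\|_{H^1}^2$ and $|u(0)|\le\|u\|_{H^1}$. ∎

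Define
$$y=|z|+2,\qquad\rho(z)=\frac2{y^2},\qquad\tau_R=\int_{-R}^R\rho=\frac{2R}{R+2}.$$
Note that $\frac12\int\rho^2=\frac16$.

**Lemma 6.** Let $R\in\mathbb N$ and $\varepsilon>0$. There are integers $R'\ge R$ and $1/b\ge4$, and a function $\tilde\rho$ supported in $[-R',R']$ and constant on the intervals of the grid $b\mathbb Z$, such that
$$0\le\tilde\rho\le\tfrac34,\qquad\|\tilde\rho-\rho\|_2\le\varepsilon,\qquad\delta\le(1-4b)p^2+(1+3b)^{-1}\tilde\rho .$$

*Proof.* Expanding $\int|u'+y^{-1}\operatorname{sgn}(z)u|^2\ge0$ gives $\delta\le p^2+\rho$. By scaling, $\delta\le\kappa p^2+\rho_\kappa$ for $0<\kappa<1$, where $\rho_\kappa(z)=\kappa^{-1}\rho(z/\kappa)$. Apply this to $\min\{|u|,|u(0)|\}$. Since $\int_{|z|>R'}\rho_\kappa\le4/R'$, we get
$$(1-4/R')\,\delta\le\kappa p^2+\rho_\kappa1_{[-R',R']}.$$
On each grid interval $I\subset[-R',R']$ put $\tilde\rho=\frac{1+3b}{1-4/R'}\sup_I\rho_\kappa$. Choose $\kappa$ close to $1$, then $R'$ large, then $b$ small. ∎

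## 3. Scaling and a priori estimates

In §§3–6 we assume $Z\ge1$ and that $B/Z^3$ is large. Define $L$, $a$ and $\beta$ by
$$L^2e^L=B/Z^3,\qquad a=e^{-L/2},\qquad\beta=Ze^L=Z/a^2 .$$
Measure lengths in units of $(ZL)^{-1}$ and energies in units of $(ZL)^2$. The field strength becomes $\beta$, and
$$H_n=\sum_{j=1}^n\big(T_j-U(x_j)\big)+\frac1{ZL}\sum_{j<k}\frac1{|x_j-x_k|},\qquad U(x)=\frac1{L|x|}.$$
All statements below are for sufficiently large $L$. The threshold may depend on auxiliary parameters such as $\varepsilon$, but never on $Z$ or on the number of particles.

Write $x=(x_\perp,z)$ and $r=|x_\perp|$. Then $T=D^2+p^2$, where $D=\sigma_\perp\cdot(-i\nabla+\mathbf A)_\perp$. Let $\Pi$ be the projection onto $\ker D$, the lowest Landau band. It commutes with $T$, and $T\ge2\beta\Pi^\perp$. The transverse Landau orbitals $\phi_q$, $q\ge0$, have distinct angular momenta and satisfy
$$\sum_q|\phi_q|^2=\frac\beta{2\pi},\qquad\int r^2|\phi_q|^2\,dx_\perp=\frac{2(q+1)}\beta .\tag{4}$$

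Let $u=\Pi^\perp u$ and $x'\in\mathbb R^3$. The Hardy and diamagnetic inequalities give
$$\||x-x'|^{-1}u\|^2\le4\langle u,(T+\beta)u\rangle\le6\langle u,Tu\rangle .$$
Since also $\|u\|^2\le\langle u,Tu\rangle/(2\beta)$, Cauchy–Schwarz gives
$$\Pi^\perp|x-x'|^{-1}\Pi^\perp\le2\beta^{-1/2}\,T\,\Pi^\perp .\tag{5}$$

The effective coupling on a field line at distance $r$ from the nucleus is
$$\ell(r)=\min\{1,\tfrac2L\log_+(1/r)\}.$$

**Lemma 7.** On antisymmetric $n$-particle functions,
$$\sum_jU(x_j)\le\sum_j\ell(r_j)\,\delta(z_j)+\frac CL\Big(\sum_jT_j+n+Z\Big).$$

*Proof.* We have
$$\frac1{|x|}\le\frac1{\max\{|z|,r,a\}}+v(x),\qquad v=|x|^{-1}1_{\{|x|\le a\}}.\tag{6}$$
The first term is at most $L\ell(r)\delta+C(p^2+1)$. This follows from Lemma 5(c) if $r\le1$ and is trivial otherwise. It remains to show that $\sum_j(T_j-v(x_j))\ge-CZ$.

Use $v\le2\Pi v\Pi+2\Pi^\perp v\Pi^\perp$ and (5). As $v$ is axially symmetric, for $\beta\ge16$ we get
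$$T-v\ge\Pi(p^2-2v)\Pi=\bigoplus_q(p^2-2v_q),\qquad v_q(z)=\int|\phi_q|^2v\,dx_\perp .$$
Also $\int v\,dz\le2\log(2a/r)1_{\{r\le a\}}$. By (3), Jensen's inequality and (4), the moduli of the negative eigenvalues sum to at most
$$\sum_q\Big(\int v_q\Big)^2\le\frac\beta{2\pi}\int_{r\le a}4\log^2(2a/r)\,dx_\perp=C\beta a^2=CZ .$$
The Pauli principle completes the proof. ∎

From now on, $\Psi$ is a normalized ground state of $H_N$ with $N\ge2Z$. By (1), $N\le CZL^2$. We single out the particle $x=x_1$, on which $T,D,p,\Pi,U$ now act, and write
$$H_N-E_N=K+T-U+W,$$
$$K=H_{N-1}-E_N\ge0,\qquad W=\frac1{ZL}\sum_{j\ge2}\frac1{|x-x_j|}.$$
These operators act on functions antisymmetric in particles $2,\dots,N$. We write $\langle X\rangle_\Phi=\langle\Phi,X\Phi\rangle$. The symbols $\mathbb P$ and $\mathbb E$ refer to the symmetric probability density $|\Psi|^2$.

**Lemma 8.** We have $\langle T+U+W\rangle_\Psi\le C$. For every real bounded Lipschitz function $f(x)$,
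$$\langle K+p^2-U+W\rangle_{f\Psi}\le\mathbb E|\partial_zf|^2+\min\big\{\mathbb E|\nabla_\perp f|^2,\ e^{-L/5}\|\nabla_\perp(f^2)\|_\infty\big\}.\tag{7}$$

*Proof.* Since $K\ge0$, we have $\langle T+W\rangle_\Psi\le\langle U\rangle_\Psi$. Lemma 7 and $\delta\le\frac14p^2+1$ give $\langle U\rangle_\Psi\le\frac12\langle T\rangle_\Psi+C$. The first claim follows.

Next, test the eigenvalue equation with $\Phi=\Pi^\perp\Psi$, and put $t=\langle T\rangle_\Phi$. The projection commutes with $K$ and $T$, so $t\le|\langle\Phi,(U-W)\Psi\rangle|$. By Cauchy–Schwarz and (5),
$$t^2\le\langle U+W\rangle_\Phi\,\langle U+W\rangle_\Psi\le C\beta^{-1/2}\frac N{ZL}\,t\le CLe^{-L/2}\,t .$$
Hence $\|D\Psi\|=\|D\Phi\|\le t^{1/2}\le e^{-L/5}$.

Finally, test the equation with $f^2\Psi$ and take real parts:
$$\langle K+p^2-U+W\rangle_{f\Psi}=\mathbb E|\partial_zf|^2-\operatorname{Re}\langle D(f^2\Psi),D\Psi\rangle .$$
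By the product rule,
$$-\operatorname{Re}\langle D(f^2\Psi),D\Psi\rangle\le-\|fD\Psi\|^2+\int|\nabla_\perp(f^2)|\,|\Psi|\,|D\Psi| .$$
Completing the square bounds this by $\mathbb E|\nabla_\perp f|^2$. Dropping the negative term bounds it by $\|\nabla_\perp(f^2)\|_\infty\|D\Psi\|$. ∎

**Lemma 9.** If $N>2Z+1$, then for every $R>0$,
$$\Big(\frac{N-1}{2Z}-1\Big)\,\mathbb P(|x|\ge R)\le\frac{2L}R .$$

*Proof.* Let $\omega(t)=t/(t+R)$ and $f^2=|x|\,\omega(|x|)$, so that $|\nabla f|^2\le1/R$. Apply (7) to $\min\{f,\Lambda\}$ and let $\Lambda\to\infty$. By monotone convergence,
$$\mathbb E(f^2W)\le L^{-1}\mathbb E\,\omega(|x|)+1/R .$$
Since $\omega$ is increasing,
$$\frac{t\omega(t)+t'\omega(t')}{t+t'}\ge\frac{\omega(t)+\omega(t')}2 .$$
Symmetrization and the triangle inequality therefore give $\mathbb E(f^2W)\ge\frac{N-1}{2ZL}\mathbb E\,\omega(|x|)$. To conclude, note that $\omega(t)\ge\frac12$ for $t\ge R$. ∎

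## 4. Local exclusion

A *cell* is a set $Q=S\times I$, where $S\subset\{r\le s_Q\}$ is measurable and $I$ is an interval of length $b_Q$. Put
$$c(Q)=1+\frac{ZL}{b_Q\log(1+b_Q/s_Q)} .$$

**Lemma 10.** Consider finitely many disjoint cells $Q$. Let $f$ be a real bounded Lipschitz function with $|f|\le2b_Q$ on each $Q$. For every $M\ge1$,
$$\langle\tfrac12p^2+W\rangle_{f\Psi}\ge M\sum_Qb_Q^{-2}\,\mathbb E(f^21_Q)-\frac{C_M}N\sum_Qc(Q).$$

*Proof.* Let $k=\lceil\sqrt{3M}\,\rceil$. Cut each cell into $k$ pieces $S\times I'$ with $|I'|=b_Q/k$. Freeze all variables except $z=z_1$. Suppose that $x_\perp\in S$ and that the piece contains $n'$ of the particles $2,\dots,N$. For these particles $|x-x_j|\le|z-z_j|+2s_Q$, so
$$\int_{I'}W\,dz\ge\frac{n'}{ZL}\log\Big(1+\frac{b_Q}{2ks_Q}\Big)\ge\frac{n'}{2kZL}\log\Big(1+\frac{b_Q}{s_Q}\Big).$$
If $n'\ge2k^2c(Q)$, this is at least $k/b_Q$. In that case Lemma 5(a), applied to $u=f\Psi$, gives
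$$\int_{I'}\big(\tfrac12|u'|^2+W|u|^2\big)\ge\frac{k^2}{3b_Q^2}\int_{I'}|u|^2\ge\frac M{b_Q^2}\int_{I'}|u|^2 .$$
Sum over these pieces and integrate over the frozen variables. We obtain the main term, except on the event that $x_1$ lies in a piece with $n'<2k^2c(Q)$.

In any configuration, at most $3k^3\sum_Qc(Q)$ particles are in this situation. By symmetry, the event has probability at most $3k^3N^{-1}\sum_Qc(Q)$. On it, the omitted integrand is at most $4M$. ∎

**Proposition 11.** $N\le CZ\log L$.

*Proof.* We may assume $N\ge5Z$. Lemma 9 then gives $\mathbb P(|x|<4L)\ge\frac12$. Define
$$g(r)=\min\{L/10,\ \max\{1,\log(L/r)\}\},\qquad\xi(r)=L/g(r)\in[10,L],$$
$$f=\min\{L,\ \max\{|z|,\xi(r)\}\}.$$
Then $|\partial_zf|\le1$. Since $\xi$ is constant for $r\le Le^{-L/10}$, we have $|\nabla_\perp(f^2)|\le2Le^{L/10}$. So the right side of (7) is at most $2$.

*Attraction.* Where $|z|\ge\xi$, we have $f^2U\le1$. Where $|z|\le\xi$, we have $f=\xi$, and we use (6). On the support of $v$ we have $f=10$, so $v$ contributes at most $100\langle U\rangle_\Psi\le C$. For the other term,
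$$\frac1L\int_{-\xi}^{\xi}\frac{dz}{\max\{|z|,r,a\}}\le\frac2L\Big(1+\log_+\frac L{\max\{r,a\}}\Big)\le\frac{22\,g(r)}L=\frac{22}\xi .$$
On $[-\xi,\xi]$, Sobolev's inequality gives $\frac{22}\xi\sup|u|^2\le\frac12\int|u'|^2+C\xi^{-2}\int|u|^2$. Applying this to $u=f\Psi$, we conclude that $\langle U\rangle_{f\Psi}\le\frac12\langle p^2\rangle_{f\Psi}+C$. Hence, by (7),
$$\langle\tfrac12p^2+W\rangle_{f\Psi}\le C .\tag{8}$$

*Cells.* Let $b$ run over the powers of $2$ in $[8,4L]$. The sets
$$\{r\le4L,\ \ b\le\max\{|z|,\xi(r)\}<2b\}$$
are disjoint and cover $\{|x|<4L\}$. Each is a disjoint union of at most four cells with $b_Q=b$, on which $b/4\le f\le2b$.

We may take $s_Q=11Le^{-L/(2b)}$. For $b\le L/2$ this follows from $g(r)>L/(2b)\ge1$, and for $b>L/2$ it follows from $r\le4L$. With $t=L/b\ge\frac14$,
$$b\log\Big(1+\frac b{s_Q}\Big)=\frac Lt\log\Big(1+\frac{e^{t/2}}{11t}\Big)\ge\frac LC .$$
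Thus $c(Q)\le CZ$, and there are at most $C\log L$ cells. Lemma 10 and (8) give
$$\frac M{32}-C_M\frac{Z\log L}N\le C .$$
Take $M$ to be a large universal constant. ∎

For the rest of the paper, fix
$$\theta=10^{-6},\qquad r_0=e^{-\theta L}.$$

**Lemma 12 (the tube).** For $A\ge1$ and $0<\varepsilon\le1$ there is $C_{A,\varepsilon}$ such that, for large $L$ and all $2\le R\le L$,
$$\mathbb P(r\le2r_0,\ R\le|z|\le2AL)\le\varepsilon+\frac{C_{A,\varepsilon}}N\Big(\frac ZR+\log L\Big).$$

*Proof.* Let $\chi(z)$ equal $1$ for $R\le|z|\le2AL$ and $0$ for $|z|\notin[R/2,4AL]$, with linear interpolation. Then $|z\chi'|\le2$. Let $\zeta(r)$ equal $1$ for $r\le2r_0$ and $0$ for $r\ge3r_0$, again with linear interpolation.

Put $f=|z|\chi^2\zeta$. Then
$$f^2U\le4A\chi^4\zeta^2,\qquad|\partial_zf|^2\le25\chi^2\zeta^2\le\frac\varepsilon2+\frac C\varepsilon\chi^4\zeta^2 .$$
The transverse error in (7) is at most $32A^2L^2e^{\theta L-L/5}\le\varepsilon/2$. Therefore
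$$\langle p^2+W\rangle_{f\Psi}\le(4A+C/\varepsilon)\,\mathbb E(\chi^4\zeta^2)+\varepsilon .$$

Use the cells $\{r\le3r_0\}\times\pm[b,2b)$, with $b=R/2,R,2R,\dots$ and $b\le4AL$. They cover the set where $f\neq0$. On each of them,
$$f\le2b,\qquad f^2/b^2\ge\chi^4\zeta^2,\qquad c(Q)\le1+\frac{2Z}{\theta b}.$$
Hence $\sum_Qc(Q)\le C(Z/R+\log(AL))$. Lemma 10 with $M=1+4A+C/\varepsilon$ now bounds $\mathbb E(\chi^4\zeta^2)$ as required. ∎

## 5. The core

For $0<s<1$, let $\mathcal N(s,R)$ be the number of particles with $|z_j|\le R$ and $\ell(r_j)>s$. The second condition means $r_j<e^{-sL/2}$.

**Proposition 13.** Let $R\in\mathbb N$, $0<\varepsilon\le1$ and $\lambda=\varepsilon/(4R)$. If $Z$ and $L$ are large in terms of $R$ and $\varepsilon$, then for all $n\le Z\sqrt L$,
$$H_n-E_{\lfloor2Z\rfloor}\ \ge\ \frac\lambda2\Big(\int_0^1|\mathcal N(s,R)-Z\tau_R|\,ds-\varepsilon Z\Big).$$

*Proof.* **Step 1: an upper bound on $E_{\lfloor2Z\rfloor}$.** This step recovers a result of [LSY]. Let $n_0=\lfloor2Z\rfloor$ and $\psi(z)=1/y$. Then
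$$\int\psi^2=1,\qquad\int\psi'^2=\int\psi^4=\tfrac1{12},\qquad\psi(0)^2=\tfrac14 .$$
Take the Slater determinant of the orbitals $\phi_q(x_\perp)\psi(z)$, $0\le q<n_0$. By (4) and Jensen's inequality,
$$\int|\phi_q|^2|x|^{-1}dx_\perp\ge(z^2+4a^2)^{-1/2}.$$
The probability density $n_0^{-1}\sum_{q<n_0}|\phi_q|^2$ is at most $1/(2\pi a^2)$. The average of $|x-x'|^{-1}$ over $x'_\perp$ against this density is therefore at most $\min\{|z-z'|^{-1},2/a\}$. The exchange term is nonpositive.

As $L\to\infty$, both $L^{-1}(z^2+4a^2)^{-1/2}$ and $L^{-1}\min\{|z|^{-1},2/a\}$ converge to $\delta$ when tested against integrable Lipschitz functions. We use the test functions $\psi^2$ and $\psi^2*\psi^2$. As $Z,L\to\infty$, this gives
$$E_{n_0}\le n_0\Big(\frac1{12}-\frac14\Big)+\frac{n_0^2}{24Z}+o(Z)=-\frac Z6+o(Z).\tag{9}$$

**Step 2: reduction to a multiplication operator.** Choose $R',b,\tilde\rho$ from Lemma 6, with $\tilde\rho$ so close to $\rho$ that, for both signs,
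$$\tfrac12\|\tilde\rho\pm\lambda1_{[-R,R]}\|_2^2\le\tfrac16\pm\lambda\tau_R+\tfrac32R\lambda^2 .\tag{10}$$
Let $I$ run over the grid intervals in $[-R',R']$, and let $\tilde\rho_I$ be the value of $\tilde\rho$ on $I$. Put $\gamma=(1+3b)^{-1}\in[\frac12,1]$, $\ell_k=\ell(r_k)$ and $G(t)=\min\{t,1\}$.

Freeze the transverse variables. The radii $r_j$ are distinct almost everywhere. Assign each pair interaction to the particle with the larger radius, and define
$$n_{k,I}=\#\{j:z_j\in I,\ r_j<r_k\},\qquad w_{k,I}=\frac1{ZL}\sum_{j:\,z_j\in I,\ r_j<r_k}\frac1{|x_k-x_j|}.$$
In this sum $|x_k-x_j|\le|z_k-z_j|+2r_k$. Hence
$$\int_{3I}w_{k,I}\,dz_k\ge\frac{2n_{k,I}}{ZL}\log\Big(1+\frac b{2r_k}\Big)\ge\frac{n_{k,I}}Z\Big(\ell_k-\frac{C_b}L\Big)_+ .$$
Apply Lemma 5(b) in the variable $z_k$, with $t_I=(\ell_k-C_b/L)_+\,G(n_{k,I}/(Zb))$. We get
$$3b\,p_k^2+\sum_Iw_{k,I}\ge\gamma\ell_k\sum_I1_I(z_k)\,G\Big(\frac{n_{k,I}}{Zb}\Big)-\frac{C_b}L .$$
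Since $0\le\ell_k\le1$, Lemma 6 gives $(1-4b)p_k^2-\ell_k\delta(z_k)\ge-\gamma\ell_k\tilde\rho(z_k)$. Combine these two bounds with Lemma 7, using $(1-C/L)T_k\ge(1-b)p_k^2$. The result is
$$H_n\ge\gamma X-C_b\frac{n+Z}L,\qquad X=\sum_k\ell_k\sum_I1_I(z_k)\Big[G\Big(\frac{n_{k,I}}{Zb}\Big)-\tilde\rho_I\Big].\tag{11}$$

**Step 3: a pointwise bound on $X$.** Write $\ell_k=\int_0^11_{\{\ell_k>s\}}ds$. Let $n_I(s)$ be the number of particles with $z_k\in I$ and $\ell_k>s$. Since $\ell$ is nonincreasing, the numbers $n_{k,I}$ of these particles are exactly $0,1,\dots,n_I(s)-1$. Thus
$$X=\int_0^1\sum_I\ \sum_{i=0}^{n_I(s)-1}\Big[G\Big(\frac i{Zb}\Big)-\tilde\rho_I\Big]\,ds .$$
For every integer $m\ge0$ and every real $c\le1$,
$$\sum_{i=0}^{m-1}G\Big(\frac i{Zb}\Big)\ge Zb\int_0^{m/(Zb)}G(t)\,dt-1\ge cm-\frac{Zb}2c^2-1 .$$
Take $c=\tilde\rho_I\pm\lambda$ for $I\subset[-R,R]$, and $c=\tilde\rho_I$ otherwise. This is allowed because $\tilde\rho\le\frac34$ and $\lambda\le\frac14$. By (10), the integrand of $X$ is at least
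$$\pm\lambda\big(\mathcal N(s,R)-Z\tau_R\big)-Z\big(\tfrac16+\tfrac32R\lambda^2\big)-2R'/b .$$
Choose the favorable sign for each $s$ and each configuration, and insert this into (11). Since $(n+Z)/L\le2Z/\sqrt L$, (9) yields
$$H_n-E_{n_0}\ge\frac\lambda2\int_0^1|\mathcal N(s,R)-Z\tau_R|\,ds-\tfrac32R\lambda^2Z-o(Z).$$
As $2R\lambda^2=\lambda\varepsilon/2$, the claim follows. ∎

By Proposition 11, Proposition 13 applies to $n=N$ and $n=N-1$ when $L$ is large. Also $E_N\le E_{\lfloor2Z\rfloor}$, because $N\ge2Z$.

## 6. The exterior, and the proof of Theorem 1

Let $J=[-1500,1500]$.

**Lemma 14 (overscreening).** Let $Z$ and $L$ exceed a universal constant. Let $f$ be a real bounded Lipschitz function vanishing on $\{r<r_0,\ z\in J\}$. Then
$$\langle K+p^2+W\rangle_{f\Psi}\ge\tfrac54\langle U\rangle_{f\Psi}.$$

*Proof.* Let $\mathcal M=\min\{\mathcal N(\frac12,14),\,2Z\}$, where only particles $2,\dots,N$ are counted. We have $\tau_{14}=\frac74$, and $|\mathcal N(s,14)-\frac74Z|\ge\frac74Z-\mathcal M$ for $s\ge\frac12$. Proposition 13 with $R=14$ and $\varepsilon=\frac18$ gives
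$$K\ge\tfrac\lambda2\big(\tfrac32Z-\mathcal M\big).$$
For large $Z$ we have $\lambda Z/2\ge1$. Taking convex combinations with $K\ge0$, we obtain
$$K\ge w\big(\tfrac32-\mathcal M/Z\big)\qquad\text{for all }0\le w\le1 .\tag{12}$$
Since $K$ does not act on particle 1, $w$ may be a function of $x$.

The particles counted in $\mathcal M$ satisfy $|z_j|\le14$ and $r_j\le e^{-L/4}\le r_0/100$. For $z\notin J$ this gives $|x-x_j|\le1.01|x|$, and so
$$W\ge0.9\,U\mathcal M/Z\qquad(z\notin J).\tag{13}$$

Now consider a line with $r\ge r_0$, and put $m=\int_JU\,dz$. Then $m\le2\theta+C/L\le3\theta$, so $m|J|\le0.01$. Since $|x_\perp-x_{j\perp}|\le1.01r$ and $U$ decreases in $|z|$,
$$\int_JW\,dz\ge\frac{\mathcal M}{1.01Z}\int_{|z|\le1486}U\,dz\ge0.98\,m\,\frac{\mathcal M}Z .$$
Lemma 5(a) and $\mathcal M\le2Z$ give
$$\int_J\big(\tfrac12|u'|^2+W|u|^2\big)\ge0.9\,\frac m{|J|}\frac{\mathcal M}Z\int_J|u|^2 .\tag{14}$$

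Define $w=0.9\,U$ for $z\notin J$, $w=0.9\,m/|J|$ for $z\in J$ and $r\ge r_0$, and $w=0$ otherwise. Adding (12), (13) and (14) cancels $\mathcal M$:
$$\langle K+\tfrac12p^2+W\rangle_{f\Psi}\ge\tfrac32\langle w\rangle_{f\Psi}.$$
For $z\notin J$ we have $\frac32w\ge\frac54U$. On $J$, for $r\ge r_0$, we use the other half of the kinetic energy and Lemma 5(a):
$$\int_J\big(\tfrac12|u'|^2+\tfrac32w|u|^2\big)\ge\frac{1.35\,m}{1+2.7\,m|J|}\sup_J|u|^2\ge\frac54\int_JU|u|^2 .$$
On the remaining set $f$ vanishes. ∎

**Lemma 15 (the exterior).** Let $A\ge1$, let $Z$ be as in Lemma 14, and let $L$ be large in terms of $A$. Then
$$\mathbb P(r>2r_0\ \text{ or }\ |z|>2AL)\le40/A .$$

*Proof.* Put $R=AL$ and
$$\chi=\min\big\{1,\ (\max\{r/r_0,\,|z|/R\}-1)_+\big\},\qquad f=\chi\sqrt{\max\{|x|,R\}} .$$
On the support of $\nabla\chi$ we have $|x|\le3R$. Therefore
$$|\partial_zf|^2\le9/R,\qquad|\nabla_\perp(f^2)|\le7R/r_0,\qquad f^2U\ge\chi^2/L .$$
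Apply (7) and Lemma 14 to $\min\{f,\Lambda\}$, and let $\Lambda\to\infty$. This gives
$$\frac{\mathbb E\chi^2}{4L}\le\frac9{AL}+7AL\,e^{\theta L-L/5}.$$
Since $\chi=1$ on the event in question, the claim follows. ∎

**Proof of Theorem 1.** For (b) we may assume $N=N_c\ge2Z$ and $\varepsilon\le\frac14$. Put $A=40/\varepsilon$. Let $C'=C_{A,\varepsilon}$ be the constant of Lemma 12, and fix an integer $R\ge\max\{2,C'/\varepsilon\}$.

Suppose first that both $Z$ and $L$ are large in terms of $\varepsilon$. We bound the expected number of electrons in three regions that cover $\mathbb R^3$.

* *Exterior:* $r>2r_0$ or $|z|>2AL$. By Lemma 15, the number is at most $\varepsilon N$.
* *Tube:* $r\le2r_0$ and $R\le|z|\le2AL$. By Lemma 12, it is at most $\varepsilon N+\varepsilon Z+C'\log L$.
* *Core:* $r\le2r_0$ and $|z|\le R$. These electrons are counted by $\mathcal N(s,R)$ for every $s\le\theta$. Apply Proposition 13 with $n=N$ and with $\theta\varepsilon$ in place of $\varepsilon$. Taking the expectation in $\Psi$ gives $\int_0^1\mathbb E|\mathcal N(s,R)-Z\tau_R|\,ds\le\theta\varepsilon Z$. Since $\tau_R\le2$, the number is at most $(2+\varepsilon)Z$.

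Adding the three bounds,
$$(1-2\varepsilon)N\le(2+2\varepsilon)Z+C'\log L .$$
If instead $Z$ is bounded in terms of $\varepsilon$, Proposition 11 gives $N\le C_\varepsilon\log L$. Since $L\le\log(B/Z^3)$, part (b) follows after renaming $\varepsilon$.

Part (a) follows from (b) with $\varepsilon=1$ when $B\ge C_1Z^3$, and from (1) otherwise. ∎

## 7. The one-dimensional models

Hypothesis (2) consists only of inequalities, so no energy bound like (9) is available. We obtain the constant $2$ from an explicit weight instead.

**Proof of Theorem 3(b).** Let $\varepsilon$ be small. We may assume $N-1\ge(2+\varepsilon)Z$. Define $L$ by $L^2e^L=(Zd)^{-2}$ and rescale as in §3. The width $d$ becomes $a=e^{-L/2}$. The attraction felt by particle $k$ is at most $U(z_k)$, and its repulsion is at least $W_k$, where now
$$U(z)=\frac1L\min\Big\{\frac1{|z|},\frac4a\Big\},\qquad W_k=\frac1{ZL}\sum_{j\ne k}\frac1{|z_k-z_j|+a}.$$

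Let $\Psi$ be the normalized bound state. It need not be symmetric, so $\mathbb P$, $\mathbb E$ and $\langle\cdot\rangle_{f\Psi}$ now include an average over the label $k$ of the distinguished particle. Testing the eigenvalue equation with $f(z_k)^2\Psi$ and using $h^{(k)}\ge E$ gives
$$\langle p^2-U+W\rangle_{f\Psi}\le\mathbb Ef'^2 .\tag{15}$$
By Lemma 5(c),
$$U\le\delta+\tfrac CL(p^2+1).\tag{16}$$
Taking $f=1$ shows that $\langle p^2\rangle_\Psi\le C$.

**Step 1: the region $|z|\ge R$.** Repeat the proof of Lemma 9 with $t=|z|+a/2$ in place of $|x|$ and with radius $R_1$. Since $tU\le3/L$, we have
$$t\,\omega(t)\,U\le\frac{\omega(t)}L+\frac a2\,\omega(t)U\le\frac{\omega(t)}L+\frac1{R_1}.$$
The result is $\mathbb P(|z|\ge R_1)\le8L/(\varepsilon R_1)$. With $A=4/\varepsilon^2$, this gives $\mathbb P(|z|\ge2AL)\le\varepsilon$.

Lemmas 10 and 12 also hold here, with the transverse variable and the cutoff $\zeta$ omitted. Their proofs use (15) in place of (7), and the average over $k$ in place of symmetry. The required lower bound on the interaction holds with $s_Q=3r_0$, because $a\le6r_0$. Hence there is an integer $R=R(\varepsilon)$ such that, for large $L$,
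$$N\,\mathbb P(|z|\ge R)\le3\varepsilon N+C_\varepsilon\log L .\tag{17}$$

**Step 2: the weight.** Recall that $y=|z|+2$, and put
$$\varphi(z)=y^2+\frac{16}y .$$
Direct computation gives $\varphi'(0)=0$ and $\int\varphi\rho^2=6$. For $z>0$ it also gives
$$\varphi'\ge0,\qquad\varphi\rho\le6,\qquad-\tfrac12\varphi''+\frac{\varphi'}y+\varphi\rho=3 .$$
Let $f(z)=\varphi(\min\{|z|,R\})^{1/2}$ and $F=f/y$. Expanding $\int|u'-(F'/F)u|^2\ge0$ gives $p^2\ge-F''/F$, where $F''$ is the distributional derivative.

The singular part of $-F''/F$ consists of $\delta$ at the origin and nonnegative point masses at $\pm R$. For $0<z<R$, and symmetrically for $-R<z<0$,
$$-f^2\frac{F''}F-f'^2=-\tfrac12\varphi''+\frac{\varphi'}y-\varphi\rho=3-2\varphi\rho .$$
For $|z|>R$ the left side equals $-\varphi(R)\rho(z)\ge-6$. Therefore
$$\langle p^2-\delta\rangle_{f\Psi}-\mathbb Ef'^2\ge\mathbb E\big[(3-2\varphi\rho)1_{\{|z|<R\}}\big]-6\,\mathbb P(|z|\ge R).\tag{18}$$

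**Step 3: the repulsion.** Divide $[-R,R]$ into intervals $I$ of length $b$. Let $n_I$ be the number of particles in $I$, and let $\varphi_I,\rho_I$ be the values of $\varphi,\rho$ at its midpoint. Each particle $j\ne k$ in $I$ contributes at least $Z^{-1}(1-C_b/L)$ to $\int_{3I}W_k\,dz_k$. By Lemma 5(b), with $G(t)=\min\{t,1\}$,
$$W_k\ge\sum_I1_I(z_k)\,G\Big(\frac{n_I-1}{Zb}\Big)-\Big(3b+\frac{C_b}L\Big)(p_k^2+1).$$
Insert this, (16) and (18) into (15), and use $\langle p^2+1\rangle_{f\Psi}\le C_R$. After multiplying by $N$,
$$\mathbb E\sum_In_I\Big[3-2\varphi_I\rho_I+\varphi_IG\Big(\frac{n_I-1}{Zb}\Big)\Big]\le6N\,\mathbb P(|z|\ge R)+C_R\Big(b+\frac{C_b}L\Big)N .\tag{19}$$

We use two elementary inequalities. First, for integers $n\ge0$,
$$n\,G\Big(\frac{n-1}{Zb}\Big)\ge n\,G\Big(\frac n{Zb}\Big)-2 .$$
Indeed, the loss vanishes if $n\ge Zb+1$, and otherwise it is at most $(Zb+1)\min\{1,1/(Zb)\}\le2$. Second, since $\rho_I\le\frac12$,
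$$tG(t)-2\rho_It\ge-\rho_I^2\qquad(t\ge0).$$
With $t=n_I/(Zb)$, the summand in (19) is therefore at least $3n_I-Zb\,\varphi_I\rho_I^2-2\varphi_I$. Moreover $\sum_Ib\,\varphi_I\rho_I^2\le6+C_Rb$.

Choose $b$ small and then $L$ large, both in terms of $\varepsilon$. We obtain
$$3N\le6Z+9N\,\mathbb P(|z|\ge R)+\varepsilon N+C_\varepsilon .$$
By (17), $(3-28\varepsilon)N\le6Z+C_\varepsilon\log L$. Since $L\le2\log\frac1{Zd}$, part (b) follows after renaming $\varepsilon$. ∎

**Proof of Theorem 3(a).** If $Zd\le1/C_1$, use (b) with $\varepsilon=1$. Otherwise, use the unscaled form of (15) with $f^2=|z|+d/2$, truncated as in Lemma 9. We have
$$f^2V_j\le3,\qquad f'^2\le\frac1{2d},\qquad\big(f(z_j)^2+f(z_k)^2\big)W_{jk}(z_j-z_k)\ge1 .$$
Hence $N\le6Z+1+1/d\le(7+C_1)Z$. ∎

**Proof of Corollary 4.** Multiply the Hamiltonian of [BR2] by $\sqrt B$ and substitute $x=\sqrt B\,z$. It becomes $h$, with $V_j(z)=\sqrt B\,\widetilde V_j(\sqrt Bz)$ and $W_{jk}(z)=\sqrt B\,\widetilde W_{jk}(\sqrt Bz)$.

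By [BR2, §2.1],
$$(x^2+m+1)^{-1/2}\le\mathsf V_m(x)\le(x^2+m)^{-1/2}.$$
Also $\mathsf V_0\le\mathsf V_0(0)=\sqrt\pi$. Since $\mu\ge\nu/2$, it follows that
$$\widetilde V_j(x)\le\min\Big\{\frac1{|x|},\frac2{\sqrt{\nu/2+1}}\Big\},\qquad\widetilde W_{jk}(x)\ge\frac1{|x|+\sqrt{2\nu}} .$$
The same bounds hold for the Slater model with $\nu=2N-2$. There, by [BR2, §2.3], $\widetilde V\le\min\{1/|x|,2\mathsf V_N\}$ and $\widetilde W(x)\ge2^{-1/2}\mathsf V_{2N-3}(x/\sqrt2)$.

Thus (2) holds with $d=\sqrt{(2\nu+4)/B}$. Since $1/d\le\sqrt B$, Theorem 3(a) gives the first claim. If $\log\log B=o(Z)$, that claim gives $N=O(Z)$. Then $Zd\to0$ in both stated regimes, and Theorem 3(b) gives $N\le(2+o(1))Z$. ∎

## References

[BD] R. Brummelhuis, P. Duclos, *Effective Hamiltonians for atoms in very strong magnetic fields*, J. Math. Phys. 47 (2006); arXiv:math-ph/0502050.

[BR1] R. Brummelhuis, M. B. Ruskai, *A one-dimensional model for many-electron atoms in extremely strong magnetic fields: maximum negative ionization*, J. Phys. A 32 (1999); arXiv:math-ph/9902025.

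[BR2] R. Brummelhuis, M. B. Ruskai, *One-dimensional models for atoms in strong magnetic fields, II: Anti-symmetry in the Landau levels*, arXiv:math-ph/0308040.

[BSY] B. Baumgartner, J. P. Solovej, J. Yngvason, *Atoms in strong magnetic fields: the high field limit at fixed nuclear charge*, Commun. Math. Phys. 212 (2000); arXiv:math-ph/9911025.

[Dy] F. J. Dyson, *Ground-state energy of a hard-sphere gas*, Phys. Rev. 106 (1957), 20–26.

[HLT] D. Hundertmark, E. H. Lieb, L. E. Thomas, *A sharp bound for an eigenvalue moment of the one-dimensional Schrödinger operator*, Adv. Theor. Math. Phys. 2 (1998), 719–731.

[HS] C. Hainzl, R. Seiringer, *A discrete density matrix theory for atoms in strong magnetic fields*, Commun. Math. Phys. 217 (2001); arXiv:math-ph/0010005.

[Li] E. H. Lieb, *Bound on the maximum negative ionization of atoms and molecules*, Phys. Rev. A 29 (1984), 3018–3028.

[LPS] D. Lundholm, F. Portmann, J. P. Solovej, *Lieb–Thirring bounds for interacting Bose gases*, Commun. Math. Phys. 335 (2015), 1019–1056.

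[LSY] E. H. Lieb, J. P. Solovej, J. Yngvason, *Asymptotics of heavy atoms in high magnetic fields: I. Lowest Landau band regions*, Commun. Pure Appl. Math. 47 (1994), 513–591.

[Na] P. T. Nam, *New bounds on the maximum ionization of atoms*, Commun. Math. Phys. 312 (2012); arXiv:1009.2367.

[OA] OpenAI, *Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms*, preprint (2026), github.com/openai/math.

[Se] R. Seiringer, *On the maximal ionization of atoms in strong magnetic fields*, J. Phys. A 34 (2001), 1943–1948; arXiv:math-ph/0006002.
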